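\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem*{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{Lem}{Lemma}

\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[On the word problem for 2-knot groups]
{On the word problem for 2-knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a locally flat 2-sphere in $S^4$ whose group has
unsolvable word problem, and that no algorithm can tell from a finite
presentation of the group of such a 2-knot whether the knot is trivial. We
also show that every finite group embeds in a 2-knot group. The proof counts
generators of relation modules and then uses
topological surgery.
\end{abstract}
\maketitle

Let $\Lambda$ be a finitely presented group which is the normal closure of an
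element $c$ of odd order $p$, and consider the group
\begin{equation}\label{pi}
\pi = \langle \Lambda, \ t \ \| \ t c t^{-1} = c^{-1} \rangle .
\end{equation}
We will look for complicated groups $\Lambda$ for which $\pi$ is a 2-knot
group. An {\em $n$-knot} is a locally flat $n$-sphere in $S^{n+2}$, and its
{\em group} is the fundamental group of its complement. The following facts
(C1)--(C2) are known.

\begin{enumerate}
\item[(C1)] For $n \ge 3$, a finitely presented group is an $n$-knot group if
and only if it is the normal closure of one element and has $H_1 = \Z$,
$H_2 = 0$ (Kervaire \cite{Ke65}). Such groups can have unsolvable word problem,
and one cannot decide whether they are cyclic, see Nabutovsky and Weinberger
\cite{NW96} and Gonz\'alez-Acu\~na, Gordon and Simon \cite{GGS10}.

\item[(C2)] For $n = 2$, Kervaire's conditions are not sufficient \cite{HW85}.
A group is a 2-knot group if it is the normal closure of one element and is
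the fundamental group of a closed orientable topological 4-manifold with
$\chi = 0$. Indeed, surgery on that element gives a homotopy 4-sphere, which is
$S^4$ by Freedman \cite{F82}; see \cite[Chapter 14]{H02}.
\end{enumerate}

The case $n=2$ of the decision problems in (C1) is left open in \cite{NW96},
\cite{GGS10}. To our knowledge, no 2-knot group with unsolvable word problem
has been found, whether the knot is smooth or only locally flat. The difficulty
is the condition $\chi = 0$. When a presentation is realized by surgeries,
every relator beyond deficiency one adds 2 to $\chi$. For this reason the
unrecognizable 4-manifolds of Markov's type, including the recent small ones of
Tancer \cite{T23} and of Kegel, Li and Ren \cite{KLR26}, have nonzero second
homology. Presentations of deficiency one, such as LOT-presentations, avoid the
difficulty, but no way of encoding an unsolvable word problem in a
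LOT-presentation seems to be known, cf.\ \cite{B15}.

One step of our proof loosely resembles the stabilization trick by which Ivanov \cite{I05}
proves the asphericity of LOT-presentations with a single conjugating word. He
adds a letter and a relator, multiplies the new relator by a consequence of the
old ones, and then recovers this consequence from the modified presentation. We
work in the relation module. Three new letters bring three new
relators, and we multiply these by so many consequences of the old relators
that the surplus relators can be dropped. Unlike Ivanov's Andrews--Curtis
moves, this changes the group, but only by a perfect kernel, and the kernel can
be removed by topological surgery.

\begin{Thm}
Let $K$ be a finitely presented elementary amenable group such that
$H_1(K) = H_2(K) = 0$ and $K$ is the normal closure of a subgroup isomorphic to
$\SL(2,5)$. Let $p$ be a sufficiently large prime, let
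$$
G = \langle c, y \ \| \ c^p = 1, \ c^{-1} y c = y^2 \rangle ,
$$
and let $\Lambda = K \wr G$ be the regular wreath product. Then the group
$\pi$ given by $(1)$ is a $2$-knot group. In particular, $K$ embeds in a
$2$-knot group.
\end{Thm}

\begin{Cor}
$(a)$ There is a $2$-knot group with unsolvable word problem.

$(b)$ There is a recursive sequence of finite presentations of $2$-knot groups
for which no algorithm decides whether the group is $\Z$, or, equivalently,
whether the knot is trivial. Hence the isomorphism problem for $2$-knot groups
is unsolvable.

$(c)$ Every finite group embeds in a $2$-knot group.
\end{Cor}

Our knots come from the disk embedding theorem, and we do not know whether they
can be smoothed. Thus we do not settle the corresponding problems for smooth or
piecewise linear 2-knots.

Several ideas are borrowed. Knot groups that split over finite subgroups
go back to \cite{GM78}, \cite{Ka83}. Merging relators in a relation module by
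means of coprime integers is familiar from work on the relation gap, see
\cite{BT07}. Lemmas 2--3 use the method of Swan and Roiter for counting
generators of lattices, see \cite{S65}, \cite{G76}, and Lemma 4 is an instance
of the plus construction of Freedman and Quinn \cite[Section 11.1]{FQ90}.
\medskip

{\em Proof of Theorem.} All modules are left modules, and $I_H$ denotes the
augmentation ideal of $\Z H$. Let $A \cong \SL(2,5)$ be the given subgroup of
$K$. Recall that $|A| = 120$, that $A$ has a presentation with two generators
$a_1, a_2$ and two relators, that $H_1(A) = H_2(A) = 0$, and that $A$ is the
normal closure of each of its noncentral elements. In particular,
$I_A^2 = I_A$.

Let $p$ be an odd prime. The group $G$ has odd order $n = p(2^p - 1)$. Denote
$$
C = \langle c \rangle, \qquad B = A^G, \qquad
S = B \rtimes G \ \le \ K^G \rtimes G = \Lambda .
$$
We identify $K$ with the factor of $K^G$ indexed by $1$ and write
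$\kappa^{[h]} = h \kappa h^{-1}$ for $\kappa \in \Z K$, $h \in G$. Since $K$ is
perfect and $G$ is the normal closure of $c$, the group $\Lambda$ is also the
normal closure of $c$.

Suppose that a group $E$ is generated by a subgroup $H$ and elements
$z_1, \dots, z_k$, and let $N$ be the kernel of
$H * F(z_1, \dots, z_k) \to E$. The $\Z E$-module $N/[N,N]$ is the
{\em relation module} of $(E, H; z_1, \dots, z_k)$. It is the first homology
group of the quotient of the Bass--Serre tree by $N$. Thus Fox derivatives
identify it with the kernel of the map
\begin{equation}\label{fox}
\Z E^k \to \Z[E/H], \qquad e_i \mapsto z_i H - H .
\end{equation}
Fix generators $x_1, \dots, x_d$ of $K$, and write $\bar x$ for this tuple. Let
$R$, $R_S$, $M$, $M_K$ be the relation modules of
$$
(\Lambda, C;\, y, a_1, a_2, \bar x), \qquad (S, C;\, y, a_1, a_2), \qquad
(\Lambda, S;\, \bar x), \qquad (K, A;\, \bar x),
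$$
respectively. There is a natural $\Z S$-homomorphism $R_S \to R$, and $M$ is
the quotient of $R$ by the $\Z\Lambda$-submodule generated by its image. We are
going to show that $R$ is generated by $d+3$ elements, one for each letter.

For $q \in \{3,5\}$, choose a subgroup $D_q \le A$ of order $q$, and let
$\sigma_q \in \Z A$ be the sum of its elements. Let $\mathcal Y$ be the set of
subsets $Y \subset G$ with $1 \in Y$ and $|Y| \le 2$. For $Y \in \mathcal Y$,
put
$$
\sigma_{Y,q} = \prod_{h \notin Y} \sigma_q^{[h]}, \qquad
J_{Y,q} = \Z B \, \sigma_{Y,q} \prod_{h \in Y} I_A^{[h]} .
$$
As a $\Z B$-module, $J_{Y,q}$ is the outer tensor product of copies of $I_A$,
indexed by $h \in Y$, and copies of $\Z[A/D_q]$, indexed by $h \notin Y$. For
an integer $b \ge 1$, consider the $\Z S$-lattice
$$
L = R_S \oplus \bigoplus_{Y \in \mathcal Y, \ q \in \{3,5\}}
\big( \Z S \otimes_{\Z B} J_{Y,q} \big)^b .
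$$

\begin{Lem}
There is a number $b$, independent of $p$, such that the $\Z\Lambda$-module $R$
is generated by $d$ elements together with the image of a $\Z S$-homomorphism
$L \to R$.
\end{Lem}

{\em Proof.} Regard $M_K \subset \Z K^d$ and $M \subset \Z\Lambda^d$ as in
\eqref{fox}. Since $K$ is finitely presented, $M_K$ has a finite generating set
$m_1, \dots, m_l$. The relative homology groups $H_1(K,A)$ and $H_2(K,A)$
vanish, so the exact sequence
$$
0 \to H_2(K,A) \to M_K / I_K M_K \to \Z^d \to H_1(K,A) \to 0
$$
shows that there are elements $\rho_1, \dots, \rho_d \in M_K$ such that
\begin{equation}\label{rho}
\rho_i = e_i + \sum_j \nu_{ij} e_j, \quad \nu_{ij} \in I_K, \qquad
M_K = \sum_i \Z \rho_i + \sum_k I_K m_k .
\end{equation}
Since $K$ is finitely generated and is the normal closure of $A$, there is a
finite set $T \subset K$ with
\begin{equation}\label{T}
I_K = \sum_{\tau \in T} \Z K \, I_A \, \tau .
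\end{equation}
None of these choices depends on $p$.

The group $\Lambda$ is obtained from $S * F(\bar x)$ by imposing the relators
of $K$ over $A$ and the commutators of $x_i$ with $a^{[h]}$ and with
$x_j^{[h]}$, where $a \in A$, $h \ne 1$. Hence $M$ is generated by $M_K$ and
the elements
$$
(1 - a^{[h]}) e_i, \qquad
v_{ij}^h = (1 - x_j^{[h]}) e_i - (1 - x_i) h e_j, \qquad a \in A, \ h \neq 1 .
$$
Let $M_1$ be the submodule generated by all $(1 - a^{[h]}) e_i$, $h \ne 1$.
Choose an integral linear combination $\theta$ of $\sigma_{\{1\},3}$ and
$\sigma_{\{1\},5}$ that has augmentation 1. Then $(1 - \theta) e_i \in M_1$, so
the element
$$
w_i = \theta \rho_i + (1 - \theta) e_i = e_i + \sum_j \nu_{ij} \theta e_j
$$
belongs to $M$.

To each $Y \in \mathcal Y$ we assign a list of elements of $M$. For
$Y = \{1\}$, it consists of $m_1, \dots, m_l$. For $Y = \{1,h\}$, it consists
of all $(1 - a^{[h]}) e_j$ and all $v_{ij}^h$. Let $M'$ be the
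$\Z\Lambda$-submodule of $M$ generated by $w_1, \dots, w_d$ and the sets
\begin{equation}\label{fam}
J_{Y,q} \, \tau m, \quad \text{where } \ \tau \in \prod_{h \in Y} T^{[h]}
\ \text{ and $m$ is in the list of $Y$.}
\end{equation}
For each pair $(Y,q)$, the number of these sets is at most
$b = |T|^2 (l + 120 d + d^2)$. Lifting the elements $\tau m$ to $R$, we extend
the map $R_S \to R$ to a $\Z S$-homomorphism $L \to R$. Thus it suffices to
prove that $M' = M$.

It follows from \eqref{T} that, for every $m$ in the list of $Y$,
\begin{equation}\label{in}
\Big( \prod_{h \in Y} I_K^{[h]} \Big) \sigma_{Y,q} \, m \subset M' .
\end{equation}

First we show that $M_1 \subset M'$. Let $a \in A$, $h \ne 1$ and
$Y = \{1,h\}$. Then
$$
(1 - a^{[h]}) w_i = (1 - a^{[h]}) e_i +
\sum_j \nu_{ij} (1 - a^{[h]}) \theta e_j .
$$
The last sum is an integral combination of the elements
$\nu_{ij} \, \sigma_{Y,q} \big( (1-a) \sigma_q \big)^{[h]} e_j$. Since
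$$
(1-a) \sigma_q \in I_A = I_A^2 = \sum_{a' \in A} I_A (1 - a') ,
$$
these elements lie in $M'$ by \eqref{in}. Hence $(1 - a^{[h]}) e_i \in M'$.

Next, the elements $m_k$ and $\rho_i$ are fixed modulo $M_1$ by $A^{[g]}$ for
all $g \neq 1$, and $v_{ij}^h$ is fixed modulo $M_1$ by $A^{[g]}$ for all
$g \ne 1, h$. So, if $m$ is one of $m_k$, $v_{ij}^h$ and $Y$ is the
corresponding set, then $\sigma_{Y,q} m \equiv q^{n - |Y|} m$ modulo $M_1$.
Using \eqref{in} for $q = 3$ and for $q = 5$, we get
\begin{equation}\label{in2}
I_K m_k \subset M', \qquad I_K I_K^{[h]} v_{ij}^h \subset M' .
\end{equation}
In addition, $w_i \equiv \rho_i$ modulo $M_1$. Now \eqref{rho} yields
$M_K \subset M'$.

It remains to treat $v_{ij}^h$. Define a $\Z K$-homomorphism
$\delta \colon \Z K^d \to \Z K$ by $\delta(e_i) = 1 - x_i$, and set
$$
\Psi(u,u') = \delta(u')^{[h]} u - \delta(u) \, h u', \qquad u, u' \in \Z K^d .
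$$
Then $\Psi$ is biadditive, $\Psi(e_i, e_j) = v_{ij}^h$, and
$\Psi(\kappa u, \kappa' u') = \kappa \, \kappa'^{[h]} \Psi(u,u')$ for
$\kappa, \kappa' \in \Z K$. By \eqref{fox}, we have
$\delta(M_K) \subset \Z K I_A$. Therefore
$\Psi(u,u') \in M_1 + \Z\Lambda M_K \subset M'$ whenever $u$ or $u'$ is in
$M_K$. Substituting $e_i = \rho_i - \sum_{i'} \nu_{ii'} e_{i'}$ in both
arguments, we obtain
$$
v_{ij}^h \equiv \sum_{i',j'} \nu_{ii'} \, \nu_{jj'}^{[h]} \, v_{i'j'}^h
\pmod{M'} ,
$$
and $v_{ij}^h \in M'$ by \eqref{in2}. \qed
\medskip

Fix $b$ as in Lemma 1. Put $\eta = 119/120$ and
$\gamma = \max_{k \ge 1} k^2 \eta^{k-2}$, and assume from now on that
\begin{equation}\label{big}
2^p - 1 > 120 \, (4 + 8 b \gamma) .
\end{equation}

\begin{Lem}
If $V$ is a finite simple $\Z S$-module on which $B$ acts nontrivially, then
$\dim \Hom_S(L, V) < 3 \dim V$, the dimensions being taken over the prime
field.
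\end{Lem}

{\em Proof.} Extend scalars to the algebraic closure $\Bbbk$ of the prime
field. By Clifford's theorem, $V$ is then a direct sum of simple
$\Bbbk B$-modules, none of which is trivial. Each of them has the form
$U = \bigotimes_{h \in G} U_h$, where the $U_h$ are simple $\Bbbk A$-modules.
Call the set of $h$ for which $U_h$ is nontrivial the {\em support} of $U$.
Then $V = \bigoplus_{Z} V_Z$, where $Z$ runs over the nonempty subsets of $G$
and $V_Z$ is the sum of the summands with support $Z$. Clearly,
$g V_Z = V_{gZ}$ for $g \in G$.

If $U_h$ is nontrivial, then $D_q$ does not act on it by scalars, because the
normal closure of $D_q$ is the perfect group $A$. Since $\dim U_h \le 120$,
every eigenspace of $D_q$ in $U_h$ has dimension at most $\eta \dim U_h$.

The space $\Hom_A(I_A, U_h)$ of derivations has dimension at most
$2 \dim U_h$, and it is zero when $U_h$ is trivial. Also,
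$\Hom_A(\Z[A/D_q], U_h) = U_h^{D_q}$. Hence $\Hom_B(J_{Y,q}, V_Z)$ is zero
unless $Y \subset Z$, and its dimension is at most
$4 \eta^{|Z|-2} \dim V_Z$. A set $Z$ with $1 \in Z$ contains exactly $|Z|$
members of $\mathcal Y$. Therefore the summands of $L$ other than $R_S$
contribute to $\dim \Hom_S(L,V)$ at most
\begin{equation}\label{e1}
8b \sum_{Z \ni 1} |Z| \, \eta^{|Z|-2} \dim V_Z =
\frac{8b}{n} \sum_{Z} |Z|^2 \eta^{|Z|-2} \dim V_Z \le
\frac{8 b \gamma}{n} \dim V .
\end{equation}

To estimate the contribution of $R_S$, let $I$ be the kernel of the
augmentation $\Z[S/C] \to \Z$. By \eqref{fox}, there is an exact sequence
$0 \to R_S \to \Z S^3 \to I \to 0$, whence
$$
\dim \Hom_S(R_S, V) = 3 \dim V - \dim \Hom_S(I,V) + \dim \Ext^1_S(I,V) .
$$
Since $V^S = 0$, the sequence $0 \to I \to \Z[S/C] \to \Z \to 0$ gives
$$
\dim \Hom_S(I,V) \ge \dim V^C, \qquad
\dim \Ext^1_S(I,V) \le \dim H^1(C,V) + \dim H^2(S,V) .
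$$
Let $\sigma = 1 + c + \dots + c^{p-1}$. As $C$ is cyclic,
$\dim H^1(C,V) = \dim V^C - \dim \sigma V$. Thus
\begin{equation}\label{e2}
\dim \Hom_S(R_S, V) \le 3 \dim V - \dim \sigma V + \dim H^2(S,V) .
\end{equation}

Choose $q \in \{3,5\}$ different from the characteristic of $\Bbbk$, and split
$V$ into eigenspaces of the abelian group $(D_q)^G$. They are indexed by tuples
$(\xi_h)_{h \in G}$ of characters of $D_q$ and are permuted by $c$. If a tuple
is fixed by $c$, then $\xi_h = \xi_{ch}$ for all $h$. Consider a summand $U$
and an element $h$ of its support. Whatever the characters at the other places
are, the condition $\xi_h = \xi_{ch}$ singles out one eigenspace of $D_q$ in
$U_h$. So the tuples fixed by $c$ account for at most $\eta \dim U$ dimensions
of $U$. The other tuples form orbits of length $p$, and their eigenspaces span
a free $\Bbbk C$-submodule of $V$. Consequently,
\begin{equation}\label{e3}
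\dim \sigma V \ge \frac{1 - \eta}{p} \dim V = \frac{\dim V}{120 \, p} .
\end{equation}

Finally, $H^1(A, \Bbbk) = H^2(A, \Bbbk) = 0$. If $U_h$ is nontrivial, then
$H^0(A, U_h) = 0$, and the presentation of $A$ gives
$\dim H^i(A, U_h) \le 2 \dim U_h$ for $i = 1, 2$. By the K\"unneth formula,
$H^i(B, V_Z) = 0$ for $i < |Z|$, and $\dim H^2(B, V_Z) \le 4 \dim V_Z$. Since
$n$ is odd, $G$ acts freely on its subsets of size 1 and 2. Hence $H^0(B,V)=0$,
while $H^1(B,V)$ and $H^2(B,V)$ are free $\Bbbk G$-modules. The
Lyndon--Hochschild--Serre spectral sequence now shows that
\begin{equation}\label{e4}
\dim H^2(S,V) \le \dim H^2(B,V)^G \le \frac 4n \dim V .
\end{equation}
Combining \eqref{e1}--\eqref{e4}, we get
$$
\dim \Hom_S(L,V) \le
\Big( 3 - \frac{1}{120 \, p} + \frac{4 + 8 b \gamma}{n} \Big) \dim V ,
$$
which is less than $3 \dim V$ by \eqref{big}. \qed

\begin{Lem}
The $\Z S$-module $L$ is generated by three elements.
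\end{Lem}

{\em Proof.} Since $I_A^2 = I_A$, we have $I_B J_{Y,q} = J_{Y,q}$, and so
$L / I_B L = R_S / I_B R_S$. Let $N$ be the kernel of the map
$C * F(y, a_1, a_2) \to G$ that kills $a_1, a_2$. This group maps onto $B$, and
$H_1(B) = H_2(B) = 0$. The five-term exact sequence gives
$R_S / I_B R_S \cong N/[N,N]$. The latter module is generated by the classes of
$c^{-1} y c y^{-2}$, $a_1$, $a_2$. Thus there is a homomorphism
$f \colon \Z S^3 \to L$ that maps onto $L / I_B L$.

Put $s = |S|$. Write the largest semisimple quotient of $L/sL$ as
$L' \oplus L''$, where $B$ acts trivially on $L'$ and nontrivially on every
simple summand of $L''$. The image of $I_B L$ in this quotient is $L''$, and
$L''$ is generated by three elements by Lemma 2. Adding to $f$ a homomorphism
into $I_B L$, we may assume that $f$ also maps onto $L''$. As $L'$ and $L''$
have no simple summand in common, $f$ maps onto $L' \oplus L''$, hence onto
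$L/sL$. Therefore the cokernel $W$ of $f$ is finite of order prime to $s$, and
$W = I_B W$. Among all $f$ with these properties, choose one for which $|W|$ is
minimal.

Suppose that $W \neq 0$. Let $V$ be a simple submodule of $W$, and let $\ell$
be its characteristic. Since $\ell$ does not divide $s$, we have
$W^B \cong W / I_B W = 0$, so $B$ acts nontrivially on $V$. Let $L_0$ be the
image and $L_1$ the kernel of $f$. The lattice $L_0$ has finite index in $L$,
so the semisimple modules $L_0 / \ell L_0$ and $L / \ell L$ have the same
composition factors. The sequence $0 \to L_1 \to \Z S^3 \to L_0 \to 0$ remains
exact modulo $\ell$. By Lemma 2,
$$
\dim \Hom_S(L_1, V) = 3 \dim V - \dim \Hom_S(L,V) > 0 .
$$
Take a nonzero $\Z S$-homomorphism $\varphi \colon L_1 \to V \subset W$. Summing
the $S$-conjugates of a $\Z$-linear lift of $\varphi$, we get a
$\Z S$-homomorphism $\psi \colon L_1 \to L$ that lifts $s \varphi$. In the same
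way, a $\Z$-linear retraction onto $L_1$ gives a $\Z S$-homomorphism
$\omega \colon \Z S^3 \to L_1$ whose restriction to $L_1$ is multiplication by
$s$.

Put $f' = f + s \psi \omega$. Since $f' \equiv f$ modulo $sL$, the cokernel of
$f'$ is finite of order prime to $s$. For $z \in \Z S^3$ we have
$f'(sz - \omega(z)) = s f(z)$. So the image of $f'$ contains $s L_0$, and hence
contains $L_0$. For $z \in L_1$, the element $f'(z)$ maps to $s^3 \varphi(z)$
in $W$. Thus the cokernel of $f'$ is a proper quotient of $W$, contrary to the
choice of $f$. \qed
\medskip

By Lemmas 1 and 3, the module $R$ is generated by $d+3$ elements. The group
$\Lambda$ is finitely presented and elementary amenable. Hence Theorem is a
consequence of (C2) and the following lemma, applied with $m = d+3$.

\begin{Lem}
Let $\Lambda$ and $c$ be as in $(1)$, with $\Lambda$ elementary amenable.
Suppose that the relation module of some $(\Lambda, C; z_1, \dots, z_m)$, where
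$C = \langle c \rangle$, is generated by $m$ elements. Then $\pi$ is the normal
closure of $t$ and is the fundamental group of a closed orientable topological
$4$-manifold $X$ with $\chi(X) = 0$.
\end{Lem}

{\em Proof.} If we kill $t$, then $c^2 = c^p = 1$, so we kill $c$ and with it
$\Lambda$.

Let $N$ be the kernel of $C * F(z_1, \dots, z_m) \to \Lambda$. Choose
$r_1, \dots, r_m \in N$ whose classes generate $N/[N,N]$, and complete them to
a finite set $r_1, \dots, r_{m+k}$ of normal generators of $N$. The quotient
$P$ of $N$ by the normal closure of $r_1, \dots, r_m$ in
$C * F(z_1, \dots, z_m)$ is perfect.

Complex conjugation of $S^3 \subset \mathbb C^2$ induces an orientation
preserving diffeomorphism of the lens space $L(p,1)$ that inverts its
fundamental group $C$. The mapping torus $X_0$ of this diffeomorphism satisfies
$$
\chi(X_0) = 0, \qquad
\pi_1 X_0 = \langle c, t \ \| \ c^p = 1, \ t c t^{-1} = c^{-1} \rangle .
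$$
We will work in the interior of the spin manifold
$W_0 = L(p,1) \times [0, \frac 12] \subset X_0$. Form the connected sum with $m$
copies of $S^1 \times S^3$, and do surgeries on disjoint circles representing
$r_1, \dots, r_m$. Call the result $W_1$. Then do surgeries on circles
representing $r_{m+1}, \dots, r_{m+k}$, and call the result $W_2$. We choose
the framings so that $W_1$ and $W_2$ are spin. Let $X_2$ be obtained from $X_0$
by replacing $W_0$ with $W_2$. Then
$$
\pi_1 W_2 = \pi_1 W_1 / P = \Lambda, \qquad \pi_1 X_2 = \pi, \qquad
\chi(X_2) = 2k .
$$

Let $g_1, \dots, g_k \subset W_2$ be the spheres $\{0\} \times S^2$ in the last
$k$ glued copies of $D^2 \times S^2$. They are disjoint, embedded and framed.
Removing these copies from $W_2$ leaves a manifold with fundamental group
$\pi_1 W_1$. In the covering of this manifold that corresponds to $P$, the
boundary of a disk $D^2 \times \{*\}$ from the $i$th copy lifts to a
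null-homologous loop, because $P = [P,P]$. Together with the disk, a
null-homology forms a 2-cycle in the universal covering of $W_2$. This gives
classes $f_1, \dots, f_k \in \pi_2 W_2$ with
$\lambda(f_i, g_j) = \delta_{ij}$, where $\lambda$ is the intersection form
over $\Z\Lambda$.

Since $W_2$ is spin, every class in $\pi_2 W_2$ is represented by a framed
immersed sphere, and the self-intersection number $\mu$ of this sphere is a
quadratic refinement of $\lambda$. Both $\lambda$ and $\mu$ vanish on the span
of $g_1, \dots, g_k$. Subtracting $\sum_{j < i} \lambda(f_i, f_j) g_j$ and then
a suitable $\Z\Lambda$-multiple of $g_i$ from $f_i$, we arrange that
\begin{equation}\label{hyp}
\lambda(f_i, g_j) = \delta_{ij}, \qquad \mu(f_i) = 0, \qquad
\lambda(f_i, f_j) = 0 \ \ \text{for} \ \ i \neq j .
\end{equation}

The sphere embedding theorem asserts the following. If framed immersed spheres
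$f_i, g_i$ in a connected 4-manifold with good fundamental group satisfy
\eqref{hyp}, then the $f_i$ are homotopic to disjoint, locally flat, framed,
embedded spheres that have geometrically dual immersed spheres. See
\cite[Chapter 5]{FQ90}, \cite[Chapter 20]{BKKPR21}, \cite{PRT}. Elementary
amenable groups are good, see \cite[Chapter 19]{BKKPR21}, so this theorem
applies in $W_2$. Let $X$ be the result of surgeries on the $k$ embedded
spheres in $X_2$. Then $\chi(X) = 0$. Because of the dual spheres, the
meridians of the embedded spheres are null-homotopic in their complement. Hence
$\pi_1 X = \pi_1 X_2 = \pi$. This proves Lemma 4 and Theorem. \qed
\medskip

{\em Proof of Corollary.} (a) By Kharlampovich \cite{Kh81}, there is a finitely
presented solvable group $Q$ with unsolvable word problem. Let $A = \SL(2,5)$,
let $Q_0 \le Q^A$ consist of the tuples whose product lies in $[Q,Q]$, and put
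$K_0 = Q_0 \rtimes A \le Q \wr A$. A subgroup of a direct product of finitely
many finitely presented groups is finitely presented if it projects onto every
pair of factors \cite[Theorem A]{BHMS13}. Hence $Q_0$ and $K_0$ are finitely
presented.

For $v \in Q$ and distinct $\alpha, \beta \in A$, let $v_{\alpha,\beta}$ be the
tuple with entries $v$ at $\alpha$, $v^{-1}$ at $\beta$ and 1 elsewhere, and
put $v_{\alpha,\alpha} = 1$. These tuples generate $Q_0$: their commutators
give $[Q,Q]$ in every coordinate, and modulo $[Q,Q]^A$ the claim is clear. Let
$\bar K_0$ be the quotient of $K_0$ by the normal closure of $A$. In
$\bar K_0$, every tuple is equal to its translates. Any two of our generators
have translates with disjoint supports, so $\bar K_0$ is abelian. Moreover,
$v_{1,\alpha\beta} = v_{1,\alpha} v_{\alpha,\alpha\beta}$, so
$\alpha \mapsto v_{1,\alpha}$ defines a homomorphism $A \to \bar K_0$. This
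homomorphism is trivial, since $A$ is perfect. Thus $\bar K_0 = 1$, that is,
$K_0$ is the normal closure of $A$. In particular, $K_0$ is perfect.

Let $K$ be the universal central extension of $K_0$. It is finitely presented
and elementary amenable, and $H_1(K) = H_2(K) = 0$. The subgroup $A$ lifts to
$K$, because $H_1(A) = H_2(A) = 0$. The normal closure of the lift maps onto
$K_0$, so it is all of the perfect group $K$. By Theorem, we obtain a 2-knot
group $\pi$ of the form \eqref{pi}. It is the free product of $\Lambda$ and
$C \rtimes \langle t \rangle$ amalgamated over $C$, and so it contains $K$.

Fix $\alpha \neq 1$ in $A$ and $a \in A$ with
$\{a, a\alpha\} \neq \{1, \alpha\}$. Given a word $v$ in the generators of $Q$,
enumerate the consequences of the relators of $Q \wr A$ until we find a word
$\tilde v$ in the generators of $K$ whose image in $K_0$ is $v_{1,\alpha}$. Put
$w = [\tilde v, a] \in K$. If $v = 1$ in $Q$, then $\tilde v$ is central in $K$
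and $w = 1$. If $v \neq 1$, then $w$ is nontrivial already in $K_0$. Hence the
word problem is unsolvable in $K$, and therefore in $\pi$.

(b) With $\pi$ and $w$ as above, put $u = [w,t]$ and
$$
\pi_w = \langle \pi, \ z \ \| \ z u z^{-1} = u t \rangle .
$$
Killing $z$ kills $t$, so $\pi_w$ is the normal closure of $z$. Let $X$ be the
manifold of Lemma 4. Surgery on a circle in $X \# (S^1 \times S^3)$ that
represents the new relator gives a closed orientable 4-manifold with $\chi = 0$
and with fundamental group $\pi_w$. By (C2), $\pi_w$ is a 2-knot group for
every $w$.

If $w = 1$ in $K$, then $t = 1$ in $\pi_w$, and
$\pi_w = \langle z \rangle \cong \Z$. Suppose that $w \neq 1$. Then
$w \in \Lambda \setminus C$, so $u$ is cyclically reduced of length 4 in the
amalgam $\pi$ and has infinite order. The element $ut$ has infinite order too,
since it generates $H_1(\pi) = \Z$. Therefore $\pi_w$ is an HNN extension of
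$\pi$ and is not cyclic. Thus $\pi_w \cong \Z$ if and only if $v = 1$ in $Q$.
It remains to recall that a 2-knot is topologically trivial if and only if its
group is $\Z$, see \cite[Section 11.7]{FQ90}.

(c) A given finite group embeds in $K = \SL(m,5)$ for some $m \ge 3$. This
group is quasisimple, has trivial Schur multiplier and contains $\SL(2,5)$, so
Theorem applies to it. \qed

\end{document}
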